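\documentclass[final,1p,times]{elsarticle}
\usepackage{amsmath,amssymb,amsfonts}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newenvironment{proof}[1][Proof]{\textbf{#1.} }{\ \rule{0.5em}{0.5em}}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\cn}{cn}
\DeclareMathOperator{\dn}{dn}

\begin{document}
\begin{frontmatter}

\title{Arnold Diffusion in the Thermodynamic Limit: Application to the Pendulum and $\phi^4$ Lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Arnold diffusion of infinitely many energies at once in the lattice of coupled pendula and in the $\phi^4$ lattice, with their usual nearest neighbour couplings. For every sufficiently small coupling $\eps$, the energies on a sublattice follow, for all $t\geq0$ and up to $O(\eps)$, any prescribed evolution which conserves energy locally and has currents below a constant times $\eps/|\log\eps|$. The constants do not depend on the size of the lattice. The speed is optimal when the remaining sites have energies within $O(\eps)$ of the separatrix level. For chains, the proportion of such sites can be made arbitrarily small. The proof shadows homoclinic excursions of pairs of neighbouring sites, chosen by a feedback rule.
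\end{abstract}

\end{frontmatter}

\section{Introduction}

In a lattice of uncoupled oscillators each site keeps its own energy. A weak coupling leaves only the total energy conserved. We ask whether the energies of the sites can then change by amounts independent of the strength of the coupling, whether infinitely many of them can do so at the same time, and which evolutions are possible.

The systems we study are
\begin{equation}
\ddot x_i=-V'(x_i)-\eps\sum_{j\sim i}W'(x_i-x_j),\qquad i\in\Lambda\subset\Z^d,
\label{eq:lattice}
\end{equation}
where the sum is over the nearest neighbours of $i$ in $\Lambda$, and the potentials are one of the pairs
\begin{align}
V(x)&=\cos x-1, & W(x)&=1-\cos x, & x&\in\R/2\pi\Z, \tag{P}\\
V(x)&=\tfrac14x^4-\tfrac12x^2, & W(x)&=\tfrac12x^2, & x&\in\R. \tag{Q}
\end{align}
These are the lattice of coupled pendula and the $\phi^4$ lattice. We show that, on a sublattice, conservation of energy and a speed limit of order $\eps/|\log\eps|$ are the only constraints on how the energies evolve.

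For $\eps=0$ we let some sites oscillate and place the others at the saddle $x=0$. This gives a normally hyperbolic invariant manifold with infinitely many central and infinitely many hyperbolic directions. Between two oscillating sites we keep two adjacent sites at the saddle. When both make a homoclinic excursion, one shortly after the other, an amount of energy of order $\eps$ passes through them. Its sign is decided by which of the two goes first. This works for all phases and frequencies of the oscillating sites. We therefore need no control of the inner dynamics, no KAM theorem and no recurrence, and all estimates are uniform in the size of the lattice.

Since the example of Arnold \cite{Arnold}, diffusion has been proved for generic perturbations of large classes of systems with finitely many degrees of freedom; see for instance \cite{Tr,DLS,GLS,CdL,DZ,CX}. For a given physical Hamiltonian the perturbation cannot be adjusted. Capi\'nski and Wodka \cite{CW}, using the mechanism of \cite{CGMM}, treated the elliptic restricted three body problem. They proved that its energy can follow any finite sequence of values from a short interval, with accuracy $O(\eps)$. That theorem is our starting point. Ours has the same form, but with infinitely many energies, any compact interval of regular values, infinite time and a sharp speed.

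The closest results are those on pendulum lattices. Kaloshin, Levi and Saprykina \cite{KLS} moved energy along a chain with a smooth coupling localised in small balls. Huang \cite{Huang} did so with a specially constructed analytic coupling. Giuliani and Guardia \cite{GG} proved diffusion along any path in an infinite lattice, for suitably chosen couplings. In these works the coupling is designed for the proof, and the energy is carried by a few sites at a time. Here the coupling is the standard one, and a positive proportion of all sites drift simultaneously. We know of no earlier result with either feature. On the other hand, \cite{GG} also gives solutions which decay in space, and we do not obtain these.

Weakly coupled lattices are better known for their stability. They have localised periodic and quasi-periodic solutions \cite{FSW,MA}, and for related chains the transport in thermal equilibrium is slower than any power of the coupling \cite{DRH}. Energy exchange has been derived for finitely many coupled Anosov flows \cite{DL}, where each site is chaotic by itself. In (\ref{eq:lattice}) each site is integrable.

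Our tools are classical. Single excursions are constructed by the Lyapunov--Schmidt form of Melnikov's method \cite{Palmer}, and are joined through boundary value problems in the manner of Shilnikov \cite{Shil}. Steering an energy by choosing between hyperbolic itineraries is an idea of \cite{GT,CG}. Melnikov potentials for several pendula appear in \cite{DLS}, and the speed $\eps/|\log\eps|$ in \cite{BBB,Tr}.

Section \ref{sec:prel} collects facts about a single oscillator. Section \ref{sec:mech} contains the shadowing theorem and describes the energy currents in the lattice. The main results are Theorems \ref{th:main} and \ref{th:blocks} in section \ref{sec:main}, and they are proved in section \ref{sec:proof}. Some computations are left to the Appendix.

\section{Preliminaries\label{sec:prel}}

\subsection{Notations}

Families indexed by sites or bonds are measured in the supremum norm. Constants, including those in $O(\cdot)$, depend only on the model, on $d$, on the energy interval $\cJ$ and, in Theorem \ref{th:blocks}, on the length $L$. They never depend on $\eps$ or $\Lambda$. We write $a\lesssim b$ if $|a|\leq C|\log\eps|^Cb$ for such a constant $C$. When two values of a variable $z$ are compared, $\delta z$ is the distance between them.

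\subsection{The single oscillator}

In both models $V(0)=V'(0)=0$, $V''(0)=-1$, and $W$ is even with $W(0)=0$, $W''(0)=1$. We call $\ddot x=-V'(x)$ the free equation. Its saddle $x=0$ has the homoclinic orbit
\[
q(t)=4\arctan e^t\quad\text{for (P)},\qquad q(t)=\sqrt2\sech t\quad\text{for (Q)}.
\]
The distance of $q$ from the saddle and all derivatives of $q$ are $O(e^{-|t|})$.

An energy $e$ is \emph{regular} if $e>\min V$ and $e\neq0$. For such $e$ we fix the following periodic solution $x_e$, with $x_e(0)=\pi$ for (P). Here $\mathbf K=\mathbf K(k)$ is the complete elliptic integral of the first kind.
\begin{center}
{\small
\begin{tabular}{llll}
model & solution & energy & period\\ \hline
(P), $e<0$ & $\dot x_e=2k\cn(t,k)$ & $2k^2-2$ & $4\mathbf K$\\
(P), $e>0$ & $\dot x_e=2k^{-1}\dn(t/k,k)$ & $2k^{-2}-2$ & $2k\mathbf K$\\
(Q), $e<0$ & $x_e=\sqrt2\,\nu\dn(\nu t,k)$, $\nu^{-2}=2-k^2$ & $\nu^4-\nu^2$ & $2\mathbf K/\nu$\\
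(Q), $e>0$ & $x_e=\sqrt2\,k\nu\cn(\nu t,k)$, $\nu^{-2}=2k^2-1$ & $k^2(1-k^2)\nu^4$ & $4\mathbf K/\nu$
\end{tabular}}
\end{center}
We write $\omega(e)$ for the frequency of $x_e$, and introduce two Melnikov potentials,
\[
M_e(s)=\int_\R\big[W(q(t-s)-x_e(t))-W(x_e(t))\big]dt,\qquad
G(s)=\int_\R W(q(t)-q(t-s))\,dt .
\]

\begin{lemma}\label{lem:mel}
For every regular $e$ we have $M_e'(0)=0$, $M_e''(0)>0$ and $\omega'(e)\neq0$. The function $G$ is even, $G'(s)\neq0$ for all large $s$, and $G'(s),G''(s)\to0$ as $s\to\infty$.
\end{lemma}

\begin{proof}
See \ref{app:mel}.
\end{proof}

\subsection{Linearised equations}

\begin{lemma}\label{lem:linear}
Let $f\in L^\infty(\R)$ and $q_\tau=q(\cdot-\tau)$.
\begin{enumerate}
\item The equation $\ddot\zeta-\zeta=f$ has a unique bounded solution, and $\|\zeta\|_{C^1}\leq C\|f\|$.
\item There is a unique pair of a bounded function $\zeta$ and a number $m$ with
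\[
\ddot\zeta+V''(q_\tau)\zeta=f-m\,\dot q_\tau,\qquad\int\zeta\dot q_\tau\,dt=0 .
\]
We have $m=\int f\dot q_\tau/\int\dot q^2$. The operator $f\mapsto\zeta$, from $L^\infty$ to $C^1$, is bounded and Lipschitz in $\tau$, uniformly in $\tau$.
\item On a compact set of points with regular energies, the first two derivatives of the time $t$ map of the free equation are $O(1+t^2)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first solution is $-\frac12e^{-|t|}*f$. The second problem is the Fredholm alternative along a homoclinic orbit \cite{Palmer}, since the bounded solutions of the homogeneous equation are the multiples of $\dot q_\tau$. The isomorphism
\[
(\zeta,m)\mapsto\Big(\ddot\zeta+V''(q_\tau)\zeta+m\dot q_\tau,\ \int\zeta\dot q_\tau\Big),\qquad W^{2,\infty}\times\R\to L^\infty\times\R,
\]
is Lipschitz in $\tau$. The norm of its inverse does not depend on $\tau$, so the inverse is Lipschitz too. The third claim is clear in action-angle variables.
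\end{proof}

\section{Diffusion mechanism\label{sec:mech}}

\subsection{Shadowing with feedback}

Let $Y$ be a metric space, and let $B$ be the closed ball of radius $\rho$ around zero in a Banach space. A state of the system is a pair $(y,u)\in Y\times B$. The variable $u$ is unstable, and is recovered from the future. The variable $y$ is propagated forwards. Fix $\mathcal L\geq1$ and $\lambda>0$ with $\lambda\mathcal L\leq\frac14$.

\begin{definition}
Let $D\subset Y$ be the closed ball of radius $\rho$ around $y_*$. A \emph{step centred at $y_*$} is a pair of maps $F:D\times B\to Y$ and $U:D\times B\to B$, of the variables $(y,v)$, such that
\begin{equation}
\delta F\leq\mathcal L\,\delta y+\tfrac12\,\delta v,\qquad\delta U\leq\tfrac12\,\delta y+\lambda\,\delta v .
\label{eq:step}
\end{equation}
The step \emph{takes $(y,u)$ to $(y',u')$} if $y'=F(y,u')$ and $u=U(y,u')$.
\end{definition}

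We want to choose each step by looking at the present state. The present state, however, depends on the steps chosen later. The next theorem provides a forecast which depends on the past only.

\begin{theorem}\label{th:shadow}
Let $y^0\in Y$. There is a rule which produces \emph{forecasts} $y_*^0=y^0,y_*^1,y_*^2,\ldots$ as follows. Once steps centred at $y_*^0,\ldots,y_*^{r-1}$ have been chosen, in any way, the rule gives $y_*^r$. Moreover, there are states $(y^k,u^k)$, $0\leq k\leq r$, starting from the given $y^0$, such that the $k$-th step takes $(y^k,u^k)$ to $(y^{k+1},u^{k+1})$ and
\[
\mathrm{dist}(y^k,y_*^k)\leq\rho .
\]
The same holds for an infinite sequence of steps.
\end{theorem}

\begin{proof}
We construct $1$-Lipschitz maps $g_r:B\to Y$, with $g_0\equiv y^0$, and set $y_*^r=g_r(0)$. Then $g_r(B)$ lies within $\rho$ of $y_*^r$. Let $(F,U)$ be a step centred at $y_*^r$. For $v\in B$ the map $u\mapsto U(g_r(u),v)$ is a $\frac12$-contraction of $B$. Its fixed point $h_r(v)$ is $2\lambda$-Lipschitz in $v$. We put
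\[
g_{r+1}(v)=F\big(g_r(h_r(v)),v\big).
\]
The Lipschitz constant of this map is at most $2\lambda\mathcal L+\frac12\leq1$.

For $r$ steps take $u^r=0$, $u^k=h_k(u^{k+1})$ and $y^k=g_k(u^k)$. For infinitely many steps take $u^k=\lim_{r\to\infty}h_k\circ\cdots\circ h_r(0)$, which exists since $2\lambda\leq\frac12$.
\end{proof}

\subsection{Energy currents in the lattice\label{sec:layout}}

We regard (\ref{eq:lattice}) as a differential equation in $\ell^\infty$. The energy of a site, and the current from $i$ to a neighbour $j$, are
\[
E_i=\tfrac12\dot x_i^2+V(x_i),\qquad J_{ij}=\tfrac\eps2W'(x_i-x_j)(\dot x_i+\dot x_j)=-J_{ji}.
\]
Differentiation gives the conservation law
\begin{equation}
\frac d{dt}\Big(E_i+\frac\eps2\sum_{j\sim i}W(x_i-x_j)\Big)=-\sum_{j\sim i}J_{ij}.
\label{eq:conservation}
\end{equation}

\begin{definition}
A \emph{layout} is a partition of $\Lambda$ into \emph{cells} of bounded size, a division of the sites into \emph{active} and \emph{passive} ones, and a family of disjoint oriented bonds between different cells. These bonds are called \emph{channels}, and their ends are called \emph{gates}. We require that:
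\begin{enumerate}
\item every bond between different cells joins two passive sites;
\item two cells joined by a bond are joined by exactly one channel;
\item every gate $i$ has exactly one active neighbour $a(i)$, and the only gate adjacent to $i$ is the other end of its channel.
\end{enumerate}
Passive sites which are not gates are called \emph{idle}. For a channel $b=(i,j)$, we let $J_b$ be the sum of the currents over all bonds from the cell of $i$ to the cell of $j$.
\end{definition}

We use two layouts.

\emph{Cubic layout.} Take any $\cN\subset\Z^d$, finite or infinite. The cells are $3n+\{-1,0,1\}^d$ for $n\in\cN$, and $\Lambda$ is their union. The active sites are the centres $3n$. If $n$ and $n+\mathbf e$ belong to $\cN$, where $\mathbf e$ is a standard basis vector, then $(3n+\mathbf e,3n+2\mathbf e)$ is a channel. Channels thus correspond to the edges of $\cN$.

\emph{Block layout.} Here $\Lambda=\Z$, and we repeat the following pattern of length $L+5$: a \emph{block} of $L$ active sites, a channel, one active site called a \emph{buffer}, and another channel. Each block or buffer forms a cell together with the two gates next to it. Channels are oriented to the right, and the blocks are numbered by $n\in\Z$.

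\section{Statement of the main result\label{sec:main}}

Let $\cJ$ be a compact interval of regular energies. In the cubic layout we prescribe measurable currents $j_b(t)$ on the edges of $\cN$, and initial energies $e_n(0)$. We define $e_n(t)$ by the continuity equation
\begin{equation}
\dot e_n=\sum_{b\text{ entering }n}j_b-\sum_{b\text{ leaving }n}j_b .
\label{eq:continuity}
\end{equation}

\begin{theorem}\label{th:main}
(Main theorem) Consider the model (P) or (Q). There are $c,\cM,\eps_0>0$, depending only on $d$ and $\cJ$, such that the following holds for every $\eps\in(0,\eps_0)$ and every $\cN\subset\Z^d$. Let $(e_n,j_b)$ satisfy (\ref{eq:continuity}) for $t\geq0$, with
\[
e_n(t)\in\cJ,\qquad|j_b(t)|\leq\frac{c\,\eps}{|\log\eps|}.
\]
Then (\ref{eq:lattice}) has a bounded solution such that, for all $t\geq0$,
\[
|E_{3n}(t)-e_n(t)|\leq\cM\eps\quad\text{for all }n\in\cN,\qquad|E_i(t)|\leq\cM\eps\quad\text{for all passive }i .
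\]
The initial state of each centre $3n$ can be any point of the orbit $x_{e_n(0)}$.
\end{theorem}

Up to constants, no other evolutions are possible for such solutions.

\begin{theorem}\label{th:converse}
For every $\cM$ there is $C$ such that the following holds for small $\eps$. Suppose that a solution in the cubic layout satisfies $|E_i(t)|\leq\cM\eps$ at the passive sites and $|E_{3n}(t)|\leq\cM$, for all $t\geq0$. Then there is a solution of (\ref{eq:continuity}) with $|j_b|\leq C\eps/|\log\eps|$ and $|E_{3n}-e_n|\leq C\eps$.
\end{theorem}

In Theorem \ref{th:main} most sites stay at the energy of the separatrix. For chains, an arbitrarily small proportion is enough.

\begin{theorem}\label{th:blocks}
Consider (P) or (Q) in the block layout, with any $L\geq1$. There are $c,\eps_0>0$ such that the following holds for every $\eps\in(0,\eps_0)$. Suppose that, for $t\geq0$ and $n\in\Z$,
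\[
L\,\dot e_n=j_{n-1}-j_n,\qquad e_n(t)\in\cJ,\qquad|j_n(t)|\leq\frac{c\,\eps}{|\log\eps|}.
\]
Then (\ref{eq:lattice}) has a bounded solution such that, for all $t\geq0$ and all $n$,
\[
|E_i(t)-e_n(t)|\leq\sqrt\eps\qquad\text{for every site }i\text{ of the $n$-th block}.
\]
The energies of the five sites between consecutive blocks stay within $O(\sqrt\eps)$ of constants: zero for the gates, and a value in $\cJ$ for the buffer.
\end{theorem}

\begin{corollary}\label{cor}
Let $\eps$ be fixed and small, and let $\cJ$ have positive length.
\begin{enumerate}
\item If $\cN$ is finite and connected, any two profiles in $\cJ^{\cN}$ with equal sums are joined by a solution, up to $\cM\eps$, in time at most $C\,|\cN|\,|\log\eps|/\eps$.
\item If $\cN=\Z^d$, a single solution comes within $2\cM\eps$ of every pattern in $\cJ^{\cN'}$, for every finite $\cN'\subset\Z^d$.
\item Let $\partial_se+\partial_\xi j=0$ on $\R\times[0,\infty)$, where $e,j$ are $C^1$, $e$ takes values in $\cJ$ and $j$ is bounded. Then there is $\kappa>0$ such that for every $N\geq1$ the chain has a solution with the following property. At each time $t=\kappa Ns$, all sites of the $n$-th block have energies within $\sqrt\eps$ of the mean of $e(\cdot,s)$ over $[n/N,(n+1)/N]$.
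\end{enumerate}
\end{corollary}

Theorem \ref{th:converse} and Corollary \ref{cor} are proved in \ref{app:converse}. Some comments on the results follow.

The threshold $\eps_0$ does not depend on $\cN$. One value of the coupling thus serves for every number of degrees of freedom, and for the infinite lattice. The drift takes place among all frequencies at once, with no resonances excluded.

The third item of Corollary \ref{cor} is a hydrodynamic limit at fixed coupling. Apart from a proportion $5/(L+5)$ of the sites, the chain realises any macroscopic evolution which conserves energy. This includes the heat equation and, on a finite time interval, the backward heat equation. By taking $\cJ$ near $\min V$ and $L$ large, we can make the mean energy per site as close to that of the ground state as we wish. Since $W'(0)=0$, these solutions extend to $\Z^d$ as functions of one coordinate.

The results have limits. The solutions are exceptional, and we claim nothing about typical initial data. Some sites must stay near the separatrix level, so the setting is a priori unstable. The active sites do not cross the separatrix, and the sites of one block share the same energy.

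\section{Proof of the main result\label{sec:proof}}

The proof has four parts:
\begin{enumerate}
\item we construct solutions on a time interval of length $O(|\log\eps|)$, during which energy passes through every channel in a chosen direction;
\item we join them by Theorem \ref{th:shadow}, choosing the directions so that prescribed currents are followed;
\item we deduce Theorem \ref{th:main} from the conservation law;
\item we use small additional currents to keep the sites of each block in phase, which gives Theorem \ref{th:blocks}.
\end{enumerate}
The first two parts apply to both layouts.

\subsection{One round of excursions}

We set
\[
T=8|\log\eps|,\qquad\rho=\eps^{3/4}.
\]
Let $\cJ'$ be a compact interval of regular energies which contains $\cJ$ in its interior. Let $\cO$ be the union of the orbits $x_e$, $e\in\cJ'$, in the phase space of one oscillator.

We denote by $z$ the family of states $(x_i,\dot x_i)$ of the active sites. For a passive site near the saddle we use the coordinates
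\[
s_i=x_i-\dot x_i,\qquad u_i=x_i+\dot x_i ,
\]
where for (P) we take the representative of $x_i$ near zero. Both $s$ and $u$ range over the ball $B$ of radius $\rho$ in $\ell^\infty$. We add a bounded family of counters $\varphi=(\varphi_b)$, one for each channel, and let $Y$ be the space of all $y=(z,s,\varphi)$. We say that $y$ is \emph{admissible} if all components of $z$ lie in $\cO$.

\begin{lemma}\label{lem:round}
There are constants $0<\gamma\leq1\leq\Gamma$ such that the following holds for small $\eps$. For every admissible $y_*$ and every family of signs $\sigma_b=\pm1$ there is a step centred at $y_*$, with $\mathcal L$ and $\lambda$ depending only on $\eps$, which has this property. If the step takes $(y,u)$ to $(y',u')$, then (\ref{eq:lattice}) has a solution on $[-T,T]$ which goes from $(z,s,u)$ to $(z',s',u')$ and satisfies
\begin{equation}
\int_{-T}^TJ_b\,dt=\eps(\varphi_b'-\varphi_b),\qquad
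\gamma\leq\sigma_b(\varphi_b'-\varphi_b)\leq\Gamma,\qquad
\int_{-T}^T|J_b|\,dt\leq\Gamma\eps .
\label{eq:round}
\end{equation}
Along this solution the passive sites have $E_i=O(\eps)$, and the active sites stay within $\rho$ of their free motions.
\end{lemma}

\begin{proof}
Let $y$ be within $\rho$ of $y_*$ and let $v\in B$. We solve (\ref{eq:lattice}) with the data $(z,s)$ at $t=-T$ and $u'=v$ at $t=T$. For an active site $i$, let $X_i$ be the free solution with the state $z_i$ at $t=-T$.

\emph{Choice of the excursions.} Each gate $i$ will follow $q_i(t)=q(t-\tau_i)$. For idle sites we put $q_i=0$. For a channel $b=(i,j)$ let $\tau_b=(\tau_i,\tau_j)$ and
\[
\Psi_b(\tau_b;z)=G(\tau_j-\tau_i)+\sum_{k\in\{i,j\}}\int_\R\big[W(q_k-X_{a(k)})-W(X_{a(k)})\big]dt .
\]
For $z=z_*$ we have $X_{a(k)}(t)=x_{e_k}(t-\vartheta_k)$, with $e_k\in\cJ'$ and with $\vartheta_k$ determined modulo the period. Then
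\[
\Psi_b(\tau_b;z_*)=M_{e_i}(\tau_i-\vartheta_i)+G(\tau_j-\tau_i)+M_{e_j}(\tau_j-\vartheta_j).
\]
By Lemma \ref{lem:mel} and compactness, there are $\mu>0$, $r_0\in(0,\frac12)$ and $S$ such that
\[
M_e''\geq4\mu\ \text{ on }[-r_0,r_0]\text{ for }e\in\cJ',\qquad
|G''|\leq\mu\ \text{ and }\ 0<|G'|\leq\tfrac12\mu r_0\ \text{ on }[S,\infty).
\]
Let $P$ bound the periods on $\cJ'$. Since $G'$ is odd, we can choose the representatives $\vartheta_i,\vartheta_j$ so that
\[
\vartheta_i\in[0,P],\qquad S+1\leq|\vartheta_j-\vartheta_i|\leq S+1+P,\qquad\sigma_bG'(\vartheta_j-\vartheta_i)>0 .
\]
From now on $\tau_b$ lies in the closed Euclidean disc $\mathcal D_b$ of radius $r_0$ around $(\vartheta_i,\vartheta_j)$. In particular all $\tau_i$ are bounded. For a constant $\gamma>0$ we have, on $\mathcal D_b$,
\begin{equation}
2\mu\,\mathrm{Id}\leq D^2\Psi_b(\cdot\,;z_*)\leq C\,\mathrm{Id},\qquad\sigma_bG'(\tau_j-\tau_i)\geq2\gamma ,
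\label{eq:hessian}
\end{equation}
and at the centre of the disc $|\nabla\Psi_b(\cdot\,;z_*)|\leq\mu r_0$.

\emph{The equations for fixed $\tau$.} Let $\tilde q$ equal $q$ for $|t|\leq T/2$, equal the limits of $q$ for $|t|\geq T/2+1$, and differ from $q$ by $O(e^{-T/2})=O(\eps^4)$ in $C^3$. Put $\tilde q_i=\tilde q(t-\tau_i)$ for gates and $\tilde q_i=0$ for idle sites. On $[-T,T]$ we look for a solution of the form
\[
x_i=X_i+\zeta_i\quad(i\text{ active}),\qquad x_i=\tilde q_i+\ell_i+\zeta_i\quad(i\text{ passive}),
\]
where
\[
\ell_i(t)=\tfrac12\big(s_ie^{-t-T}+v_ie^{t-T}\big),\qquad\text{so that}\qquad|\ell_i|+|\dot\ell_i|\leq2\rho\,e^{|t|-T}.
\]
Write $f_i=\sum_{j\sim i}W'(x_i-x_j)$. For an active site we require
\begin{equation}
\ddot\zeta_i+V''(X_i)\zeta_i=-\eps f_i+N_i,\qquad\zeta_i(-T)=\dot\zeta_i(-T)=0,
\label{eq:active}
\end{equation}
with $N_i=V'(X_i)+V''(X_i)\zeta_i-V'(X_i+\zeta_i)$. For a passive site we require that $\zeta_i$ be a bounded solution on all of $\R$ of
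\begin{equation}
\ddot\zeta_i+V''(q_i)\zeta_i=-\eps f_i+N_i-m_i\dot q_i,\qquad\int\zeta_i\dot q_i\,dt=0,
\label{eq:passive}
\end{equation}
where the number $m_i$ is present only for gates. Here, for $|t|\leq T$,
\begin{align*}
N_i={}&-\big[\ddot{\tilde q}_i+V'(\tilde q_i)\big]-\big(1+V''(\tilde q_i)\big)\ell_i+\big(V''(q_i)-V''(\tilde q_i)\big)\zeta_i\\
&-\big[V'(\tilde q_i+\ell_i+\zeta_i)-V'(\tilde q_i)-V''(\tilde q_i)(\ell_i+\zeta_i)\big],
\end{align*}
and for $|t|>T$ we set $f_i=0$ and $N_i=(1+V''(q_i))\zeta_i$.

If all $m_i$ vanish, then (\ref{eq:active}) and (\ref{eq:passive}) say that $x$ solves (\ref{eq:lattice}) on $[-T,T]$. In that case a passive $\zeta_i$ is a bounded solution of $\ddot\zeta_i=\zeta_i$ for $|t|>T$. Hence $\zeta_i-\dot\zeta_i=0$ at $-T$ and $\zeta_i+\dot\zeta_i=0$ at $T$, so $x$ has the required boundary data.

We work in the ball $\sup_i\|\zeta_i\|_{C^1}\leq\rho$. Recall that $1+V''(\tilde q_i)=O(e^{-|t|})$. For passive sites this gives
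\begin{equation}
N_i=O(\rho^2),\quad\partial_{\tau_i}N_i=O(\rho^2),\quad\partial_{\zeta_i}N_i=O(\rho),\quad\partial_{\ell_i}N_i=O(\rho+e^{-|t|}).
\label{eq:N}
\end{equation}
For active sites $N_i=O(\rho^2)$, $\partial_{X_i}N_i=O(\rho^2)$ and $\partial_{\zeta_i}N_i=O(\rho)$. The functions $f_i$ are bounded and Lipschitz in $x$.

We invert the left hand sides of (\ref{eq:active}) and (\ref{eq:passive}) by Lemma \ref{lem:linear}. For (\ref{eq:active}) we use variation of constants, and the inverse has norm $\lesssim1$ and Lipschitz constant $\lesssim1$ in $z$. Since $\rho^2=\eps^{3/2}$, we obtain a map of the ball into itself with Lipschitz constant $\lesssim\rho$. Its fixed point satisfies, in the $C^1$ norm,
\begin{equation}
\zeta\lesssim\eps,\qquad\zeta_i=O(\eps)\ \text{ for passive }i,\qquad
\delta\zeta\lesssim\eps(\delta z+\delta\tau)+\rho(\delta s+\delta v).
\label{eq:zeta}
\end{equation}

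\emph{The equations for $\tau$.} By Lemma \ref{lem:linear}, the condition $m_i=0$ for a gate reads
\begin{equation}
\int_\R\big(-f_i+\eps^{-1}N_i\big)\dot q_i\,dt=0 .
\label{eq:solv}
\end{equation}
In $f_i$, replace the active sites by $X_k$ and the passive sites by $q_k$, for all $t\in\R$. The idle neighbours then contribute $\int W'(q_i)\dot q_i\,dt=0$. The two remaining neighbours turn $-\int f_i\dot q_i$ into $\partial_{\tau_i}\Psi_b(\tau_b;z)$. So the two equations (\ref{eq:solv}) of a channel take the form
\begin{equation}
\nabla\Psi_b(\tau_b;z)+R_b(\tau,z,s,v)=0 .
\label{eq:reduced}
\end{equation}
We claim that
\begin{equation}
R\lesssim\eps^{1/2},\qquad\delta R\lesssim\eps^{1/2}(\delta\tau+\delta z+\delta s+\delta v).
\label{eq:R}
\end{equation}
The terms which contain $\ell$ or $\delta\ell$ as a factor are integrated against $\dot q_i$, and $\int_{-T}^Te^{-|t|}e^{|t|-T}dt\lesssim\eps^8$. The cut-off and the tails $|t|>T$ give errors $\lesssim\eps^4$. By (\ref{eq:zeta}), the rest of the error made in $f_i$ has size and Lipschitz constant $\lesssim\rho$. By (\ref{eq:N}) and (\ref{eq:zeta}), the term $\eps^{-1}N_i$ has size $O(\rho^2/\eps)$, and the rest of its variation is $\lesssim(\rho^2\delta\tau+\rho\,\delta\zeta)/\eps$. As $\rho^2/\eps=\eps^{1/2}$, this proves (\ref{eq:R}).

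By Lemma \ref{lem:linear}, $\nabla\Psi_b$ and $D^2\Psi_b$ have Lipschitz constants $\lesssim1$ in $z$. Take $\beta=1/C$, with $C$ from (\ref{eq:hessian}), and consider
\[
\tau_b\longmapsto\tau_b-\beta\big(\nabla\Psi_b(\tau_b;z)+R_b\big)
\]
on the product of the discs $\mathcal D_b$, with the supremum of the Euclidean distances. Its Lipschitz constant is at most $1-2\beta\mu+o(1)$. It moves the centre by at most $\beta\mu r_0+o(1)$. It is therefore a contraction of the product into itself. The fixed point solves (\ref{eq:reduced}), and
\begin{equation}
\delta\tau\lesssim\delta z+\eps^{1/2}(\delta s+\delta v).
\label{eq:tau}
\end{equation}

\emph{The step.} We have now a solution of (\ref{eq:lattice}). Its remaining boundary values are
\[
z'=(X+\zeta,\dot X+\dot\zeta)(T),\qquad s'=se^{-2T}+(\zeta-\dot\zeta)(T),\qquad u=ve^{-2T}+(\zeta+\dot\zeta)(-T).
\]
By (\ref{eq:zeta}), $s'$ and $u$ belong to $B$. We define $\varphi'$ by the first equality in (\ref{eq:round}), and put $F(y,v)=(z',s',\varphi')$ and $U(y,v)=u$.

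The bonds which contribute to $J_b$ join passive sites. Along them both $W'(x_i-x_j)$ and $\dot x_i+\dot x_j$ are $O(e^{-|t|}+\rho)$, which gives the last bound in (\ref{eq:round}). By the third condition on a layout, the ends of these bonds other than the channel $b=(i,j)$ are idle. The leading term of $\varphi_b'-\varphi_b$ is therefore
\[
\frac12\int_\R W'(q_i-q_j)(\dot q_i+\dot q_j)\,dt=\int_\R W'(q_i-q_j)\dot q_j\,dt=G'(\tau_j-\tau_i),
\]
and the error is $\lesssim\rho$. With (\ref{eq:hessian}) this proves (\ref{eq:round}). The same bounds on the two factors show that
\[
\delta(\varphi'-\varphi)\lesssim\delta\tau+\delta\zeta+\rho(\delta s+\delta v).
\]
Combining this with (\ref{eq:zeta}) and (\ref{eq:tau}) we get
\[
\delta F\lesssim\delta y+\eps^{1/2}\delta v,\qquad\delta U\lesssim\rho\,(\delta y+\delta v).
\]
So (\ref{eq:step}) holds with $\mathcal L\lesssim1$ and $\lambda\lesssim\rho$, and $\lambda\mathcal L\leq\frac14$ for small $\eps$.

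Finally, $q_i$ has zero energy, and the gradient of the energy at $(q_i,\dot q_i)$ is $O(e^{-|t|})$. For a passive site we thus have $E_i=O(\eps^4+\rho e^{-T}+\|\zeta_i\|_{C^1}+\rho^2)=O(\eps)$.
\end{proof}

\subsection{Following prescribed currents}

We divide the time axis into \emph{rounds} $[t_r,t_{r+1}]$, where $t_r=2rT$. Fix an initial state $z^0$ of the active sites. We apply Theorem \ref{th:shadow} with $y^0=(z^0,0,0)$ and with the steps of Lemma \ref{lem:round}. This can be continued for as long as the forecasts are admissible.

\begin{lemma}\label{lem:track}
At the start of the $r$-th round, let us request currents $\bar J_b(t)$ for $t\in[t_r,t_{r+1}]$, with
\begin{equation}
|\bar J_b|\leq\frac{\gamma\,\eps}{16|\log\eps|}.
\label{eq:capacity}
\end{equation}
They may depend in any way on the forecasts $y_*^0,\ldots,y_*^r$. Then the signs can be chosen so that the following holds. If $y_*^0,\ldots,y_*^{r-1}$ are admissible, there is a solution of (\ref{eq:lattice}) on $[0,t_r]$ with $z(0)=z^0$ such that
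\begin{equation}
\Big|\int_0^t(J_b-\bar J_b)\,dt\Big|\leq5\Gamma\eps,\qquad E_i=O(\eps)\ \text{ for passive }i,\qquad\mathrm{dist}(z(t_k),z_*^k)\leq\rho ,
\label{eq:track}
\end{equation}
for all $t\leq t_r$ and $k\leq r$. If all forecasts are admissible, there is such a solution on $[0,\infty)$.
\end{lemma}

\begin{proof}
Let $A_b^k=\eps^{-1}\int_0^{t_k}\bar J_b\,dt$. By (\ref{eq:capacity}), $|A_b^{k+1}-A_b^k|\leq\gamma$. In the $k$-th round we take $\sigma_b=-1$ if the forecast satisfies $\varphi^k_{*,b}\geq A_b^k$, and $\sigma_b=1$ otherwise. Theorem \ref{th:shadow} gives a sequence of states, and the corresponding solutions from Lemma \ref{lem:round} join into one solution.

Let $\Delta^k=\varphi_b^k-A_b^k$. We show by induction that $|\Delta^k|\leq3\Gamma$, starting from $\Delta^0=0$. If $\sigma_b=-1$ then $\Delta^k\geq-\rho$, and by (\ref{eq:round})
\[
-\rho-\Gamma-\gamma\leq\Delta^{k+1}\leq\Delta^k .
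\]
The case $\sigma_b=1$ is symmetric. Inside a round, the integral in (\ref{eq:track}) changes by at most $(\Gamma+\gamma)\eps$.
\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem \ref{th:main}]
Take $c=\gamma/16$ and request $\bar J_b=j_b$. Suppose that the first $r$ forecasts are admissible, and consider the solution on $[0,t_r]$ from Lemma \ref{lem:track}. We sum (\ref{eq:conservation}) over the cell of $n$. The currents inside the cell cancel. The passive sites and the coupling terms have energy $O(\eps)$. By (\ref{eq:track}) and (\ref{eq:continuity}),
\begin{equation}
E_{3n}(t)=E_{3n}(0)+e_n(t)-e_n(0)+O(\eps)=e_n(t)+O(\eps),
\label{eq:final}
\end{equation}
with a constant independent of $r$.

The energy of each centre thus stays well inside $\cJ'$. By continuity the centre remains in $\cO$, at a definite distance from its boundary. The forecast $z_*^r$ lies within $\rho$ of $z(t_r)$, so $y_*^r$ is admissible. By induction all forecasts are admissible. Lemma \ref{lem:track} then gives a solution on $[0,\infty)$, and (\ref{eq:final}) holds for it.
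\end{proof}

\subsection{Keeping the blocks in phase}

In the block layout the channels act only on the two ends of a block. The inner sites will follow because they are in resonance with the ends. Put $\eta=1/|\log\eps|$.

We group the rounds into \emph{stages} of equal length, between $\eps^{-1/2}$ and $2\eps^{-1/2}$. On the channel which enters the $n$-th block we request the current $j_{n-1}$. On the channel which leaves it we request $j_n+\eps w_n$. The correction $w_n$ will be chosen at the start of each stage.

Fix a block and a stage starting at time $t_0$. Number the sites of the block by $k=1,\ldots,L$, and write $e=e_n(t_0)$. Each site has an angle $\theta_k\in\R/2\pi\Z$, defined by
\[
(x_k,\dot x_k)=(x_{E_k},\dot x_{E_k})\big(\theta_k/\omega(E_k)\big).
\]
We use the slow time $\mathsf s=\sqrt\eps\,(t-t_0)$ and the vector $Z\in\R^{2L-1}$ with components
\[
I_k=\frac{E_k-e}{\sqrt\eps}\quad(1\leq k\leq L),\qquad\psi_k=\theta_k-\theta_{k+1}\quad(1\leq k<L).
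\]
Let $a>0$ be the mean of $\dot x_e^2/\omega(e)$ over a period. Let $A$ be the matrix of the linear system
\[
I_k'=a(\psi_{k-1}-\psi_k),\qquad\psi_k'=\omega'(e)(I_k-I_{k+1}),\qquad\text{where }\psi_0=\psi_L=0,
\]
and let $\mathbf b$ be the unit vector in the direction of $I_L$.

\begin{lemma}\label{lem:average}
Consider a solution from Lemma \ref{lem:track}. During the stage, and for as long as $|Z|\leq1$,
\[
Z(\mathsf s)=Z(0)+\int_0^{\mathsf s}(AZ-w_n\mathbf b)\,d\mathsf s+O\Big(c\eta+\sqrt\eps+\sup_{[0,\mathsf s]}|Z|^2\Big).
\]
\end{lemma}

\begin{proof}
We have $\dot\theta_k=\omega(E_k)+O(\eps)$. Hence $\dot\psi_k=\sqrt\eps\,\omega'(e)(I_k-I_{k+1})+O(\eps)$, and integration gives the equations for $\psi_k$.

Since $W'(0)=0$ and $W''(0)=1$, the current inside the block is
\[
J_{k,k+1}=\eps\big[\psi_k\,p(\theta_k)+O(\psi_k^2+\sqrt\eps)\big],\qquad p(\theta)=\frac{\dot x_e(\theta/\omega(e))^2}{\omega(e)} .
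\]
The function $p-a$ has a periodic primitive. Also $\dot\theta_k=\omega(e)+O(\sqrt\eps)$ and $\dot\psi_k=O(\sqrt\eps)$. Integration by parts shows that $\int\psi_k(p(\theta_k)-a)\,dt=O(1)$ over any part of the stage. Therefore
\[
\eps^{-1/2}\int J_{k,k+1}\,dt=a\int\psi_k\,d\mathsf s+O\big(\sqrt\eps+\sup|Z|^2\big).
\]

The gates have energy $O(\eps)$. By (\ref{eq:conservation}) and (\ref{eq:track}), the energy which enters the site $1$ from the left is $\int j_{n-1}dt+O(\eps)$. The energy which leaves the site $L$ to the right is $\int(j_n+\eps w_n)dt+O(\eps)$. The integrals of $j_{n-1}$ and $j_n$ are at most $2c\eta\sqrt\eps$. Integrating (\ref{eq:conservation}) and dividing by $\sqrt\eps$ gives the equations for $I_k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:blocks}]
Order the coordinates as $I_L,\psi_{L-1},I_{L-1},\ldots,\psi_1,I_1$. Then $A$ is tridiagonal, and by Lemma \ref{lem:mel} its off-diagonal entries $\pm a$, $\pm\omega'(e)$ are nonzero. Hence $\mathbf b,A\mathbf b,\ldots,A^{2L-2}\mathbf b$ form a basis. By Kalman's criterion \cite{Sontag}, for every $Z_*$ there is a function $w$ which steers $Z'=AZ-w\mathbf b$ from $Z_*$ to zero during the stage, with $|w|\leq C_1|Z_*|$. The constant $C_1$ is uniform for $e\in\cJ$.

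At the start of each stage we compute $Z_*$ from the forecast and take this $w$ as $w_n$. By (\ref{eq:track}), $Z_*-Z(0)=O(\rho/\sqrt\eps)=O(\eps^{1/4})$. At $t=0$ we place all sites of the $n$-th block at one point of the orbit $x_{e_n(0)}$, so that $Z=0$. We place the buffers on any orbits $x_e$ with $e\in\cJ$.

We claim that, for a suitable $C_2$, every solution from Lemma \ref{lem:track} satisfies
\begin{equation}
|Z(0)|\leq C_2c\eta\qquad\text{at the start of each stage, for each block.}
\label{eq:lock}
\end{equation}
Suppose that this holds for one stage. For small $\eps$ we then have $|w_n|\leq2C_1C_2c\eta$. For as long as $|Z|\leq\eta^{2/3}$, the error in Lemma \ref{lem:average} is $O(c\eta)+o(\eta)$, and Gronwall's inequality gives $Z=O(\eta)$. So the bound $\eta^{2/3}$ is never reached.

Now compare $Z$ with the solution of the linear system from $Z_*$, which ends at zero. At the end of the stage we get $|Z|\leq C_3c\eta+o(\eta)$, where $C_3$ does not depend on $C_2$ or $c$. Passing to the value of $e$ for the next stage changes $Z$ by at most $C_4c\eta$. Thus (\ref{eq:lock}) propagates with $C_2=C_3+C_4+1$. We now fix $c$ so that $c(1+2C_1C_2)\leq\gamma/16$. Then the requested currents satisfy (\ref{eq:capacity}).

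It follows that $|E_i-e_n(t)|=O(\eta\sqrt\eps)\leq\sqrt\eps$ throughout the $n$-th block. Summing (\ref{eq:conservation}) over its cell and using (\ref{eq:track}), we find
\[
\sum_{k=1}^LE_k(t)=L\,e_n(t)-\eps\int_0^tw_n\,dt+O(\eps).
\]
Hence $\eps\int_0^tw_n\,dt=O(\sqrt\eps)$. The buffer to the right of this block is requested to receive $j_n+\eps w_n$ and to pass on $j_n$. Its energy therefore changes by $\eps\int_0^tw_n\,dt+O(\eps)=O(\sqrt\eps)$.

These bounds hold on $[0,t_r]$ whenever the first $r$ forecasts are admissible, with constants independent of $r$. As in the proof of Theorem \ref{th:main}, they imply that the next forecast is admissible. So all forecasts are admissible, and the bounds hold for the solution on $[0,\infty)$.
\end{proof}

\appendix

\section{Proof of Lemma \ref{lem:mel}\label{app:mel}}

\begin{proof}
The Fourier series of $\cn$ and $\dn$ are cosine series with nonnegative coefficients and a positive first harmonic \cite[Chapter XXII]{WW}. The Fourier transforms of $\sech$ and $\sech^2$ are positive. We also use the function
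\[
g(s)=\int_\R\sech t\,\sech(t-s)\,dt=\frac{2s}{\sinh s}.
\]

For (Q), expanding the squares gives
\[
M_e(s)=\mathrm{const}-\sqrt2\int\sech(t-s)\,x_e(t)\,dt,\qquad G(s)=\mathrm{const}-2g(s).
\]
For (P) we use the identity
\[
W(\alpha-\beta)=W(\alpha)+W(\beta)-(1-\cos\alpha)(1-\cos\beta)-\sin\alpha\sin\beta .
\]
We have $1-\cos q=2\sech^2$, $\sin q=2\sech'$, $1-\cos x_e=\frac12\dot x_e^2-e$ and $\sin x_e=\ddot x_e$. After an integration by parts,
\begin{align*}
M_e(s)&=\mathrm{const}-\int\sech^2(t-s)\,\dot x_e^2(t)\,dt+2\int\sech''(t-s)\,\dot x_e(t)\,dt,\\
G(s)&=\mathrm{const}-4\int\sech^2t\,\sech^2(t-s)\,dt+4g''(s).
\end{align*}

In both models we obtain
\[
M_e(s)=\mathrm{const}-\sum_{l\geq1}c_l\cos(l\omega(e)s),\qquad c_l\geq0,\quad c_1>0 .
\]
Hence $M_e'(0)=0$ and $M_e''(0)>0$. The integral in the last formula for $G$ is $O(se^{-2s})$, together with its derivatives. As $s\to\infty$ we thus have $G'(s)\sim8se^{-s}$ for (Q) and $G'(s)\sim-16se^{-s}$ for (P). In both cases $G''(s)=O(se^{-s})$.

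It remains to check that $\omega'\neq0$. In each row of the table in section \ref{sec:prel}, the energy is a function of $k$ with nonzero derivative. Since $\mathbf K'>0$, the period has positive derivative in $k$ in the first, second and fourth rows. In the third row it equals
\[
2\mathbf K\sqrt{2-k^2}=2\sqrt2\int_0^{\pi/2}\frac{d\alpha}{\sqrt{1+\kappa\cos2\alpha}},\qquad\kappa=\frac{k^2}{2-k^2}.
\]
This is an even function of $\kappa$ with positive second derivative, so its derivative is positive for $\kappa>0$.
\end{proof}

\section{Proofs of Theorem \ref{th:converse} and Corollary \ref{cor}\label{app:converse}}

\begin{proof}[Proof of Theorem \ref{th:converse}]
All positions and velocities are bounded, so each site solves the free equation up to an error $O(\eps)$. By Gronwall's inequality there is $\alpha>0$ such that, during any time interval of length $\alpha|\log\eps|$, a passive site stays within $\sqrt\eps$ of a free solution of energy $O(\eps)$.

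Such a free solution either has period at least a constant times $|\log\eps|$, or has zero energy. Its orbit has bounded length. Hence $\int|\dot x_i|\,dt=O(1)$ over the interval. The current $J_b$ involves only passive sites, so $\int|J_b|\,dt=O(\eps)$ over the same interval.

Divide the time axis into such intervals, and let $j_b$ be the mean of $J_b$ on each of them. Then $|j_b|\leq C\eps/|\log\eps|$ and $\int_0^t(J_b-j_b)\,dt=O(\eps)$. Take $e_n(0)=E_{3n}(0)$ and sum (\ref{eq:conservation}) over each cell.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
1. The difference of the two profiles has zero sum. It can be transported along a spanning tree of $\cN$, with at most $C|\cN|$ passing through each edge. We do so at a constant rate allowed by Theorem \ref{th:main}. The profile then moves along a segment, which lies in $\cJ^{\cN}$.

2. Start from the constant profile equal to the midpoint $\bar e$ of $\cJ$. Any pattern on a finite set extends to a profile with values in $\cJ$ which has mean $\bar e$ on a large box and equals $\bar e$ outside it. As in the first item, we can move to this profile and back. We do this in turn for a countable dense family of patterns, and apply Theorem \ref{th:main} to the resulting evolution.

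3. Let $e_n(t)$ be the stated mean at $s=t/(\kappa N)$, and let $j_n(t)=(L/\kappa)\,j((n+1)/N,s)$. Then $L\dot e_n=j_{n-1}-j_n$. Theorem \ref{th:blocks} applies as soon as $\kappa\geq L\sup|j|\,|\log\eps|/(c\eps)$.
\end{proof}

\end{document}
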